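\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\A{{\bf A}}
\newcommand\LL{\mathcal{L}}
\newcommand\RR{\mathcal{R}}
\newcommand\NN{\mathcal{N}}
\newcommand\one{\mathbf{1}}
\newcommand\Neg{\mathrm{Neg}}
\newcommand\lf{\mathsf{l}}
\newcommand\rt{\mathsf{r}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}
\title[Bochner-Riesz means of order zero]{Almost everywhere convergence of Bochner-Riesz means of order zero in the plane, up to an iterated logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lusin's problem in two dimensions asks whether the circular partial sums of an $L^2$ function converge almost everywhere. The Rademacher-Menshov theorem gives convergence when $\sum|\hat f(m)|^2(\log|m|)^2<\infty$. We show that $\sum|\hat f(m)|^2(\log\log|m|)^6<\infty$ is enough, and that the partial sums of every $L^2$ function are $o((\log\log\lambda)^3)$ almost everywhere. The same results hold for Fourier integrals in $\R^2$ and for the spectral expansions of critical magnetic Schr\"odinger operators. We also bound the weak $(2,2)$ norm of the maximal Bochner-Riesz operator of order $\delta$ in $\R^2$ by $C(\log\frac1\delta)^3$, in place of the classical $C/\delta$. The main new tool is a Rademacher-Menshov inequality in which the set of admissible radii varies from point to point.
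\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be one of the following three operators: the Laplacian $\Delta=-\partial_1^2-\partial_2^2$ on $\R^2$, the Laplacian on $\T^2=\R^2/2\pi\Z^2$, or the Friedrichs extension of the critical magnetic Schr\"odinger operator
\begin{equation}\label{LA}
\LL_\A=-\Big(\nabla+i\frac{\A(\hat x)}{|x|}\Big)^2,\qquad x\in\R^2\setminus\{0\},\quad \hat x=\frac x{|x|}.
\end{equation}
Here $\A\in W^{1,\infty}(\mathbb S^1;\R^2)$ and $\A(\hat x)\cdot\hat x=0$, the model case being the Aharonov-Bohm potential. The Bochner-Riesz means of order $\delta>0$ are $S^\delta_\lambda(L)=(1-L/\lambda^2)_+^\delta$. The means of order zero are the partial sums
\[
S_\lambda(L)=\one_{[0,\lambda)}(\sqrt L).
\]
On the torus these are the circular sums $\sum_{|m|<\lambda}\hat f(m)e^{im\cdot x}$.

For $\delta>0$ the planar theory is well developed. Carleson and Sj\"olin \cite{CS} found the range of $L^p$-boundedness of $S^\delta_\lambda(\Delta)$, other proofs were given by Fefferman \cite{F3} and C\'ordoba \cite{Co}, and Carbery \cite{Cb} treated the maximal operator for $p\ge2$. Miao, Yan and Zhang \cite{MYZ} showed that the Carleson-Sj\"olin range is also the correct one for $\LL_\A$. A proof of the Bochner-Riesz conjecture in $\R^3$ has recently been announced in \cite{OAI}. All these theorems stop short of $\delta=0$. At that order, Fefferman \cite{F1} proved that $S_\lambda(\Delta)$ is bounded on $L^p$ only for $p=2$; see \cite{CSe} for recent work on its mollifications.

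The basic question that remains at $\delta=0$ is the two-dimensional Lusin problem: does $S_\lambda(\Delta)f\to f$ almost everywhere for every $f\in L^2$? In one dimension this is Carleson's theorem \cite{Ca}. The one-dimensional theory also covers polygonal sums \cite{F2} and radial functions \cite{Pr}. For circular sums of general functions, the best criterion known to us is
\begin{equation}\label{classical}
\log(2+L)f\in L^2;
\end{equation}
see \cite{AIN} for Fourier series and \cite{CSo,CMP,MMP} for Fourier integrals and other spectral expansions. It comes from the Rademacher-Menshov inequality (see \cite{KS})
\begin{equation}\label{RM}
\Big\|\max_{m\le n}\Big|\sum_{j\le m}g_j\Big|\Big\|_2\lesssim\log(n+1)\Big(\sum_{j\le n}\|g_j\|_2^2\Big)^{1/2},
\end{equation}
which holds for arbitrary orthogonal functions $g_j$ and uses nothing about the circle.

We replace the logarithm in \eqref{classical} by a power of the iterated logarithm.

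\begin{theorem}\label{thm:ae}
Let $L$ be any of the three operators above, and let $f\in L^2$.
\begin{itemize}
\item[(i)] If $\big(\log\log(16+L)\big)^3f\in L^2$, then $S_\lambda(L)f\to f$ almost everywhere as $\lambda\to\infty$.
\item[(ii)] In every case, $S_\lambda(L)f(x)=o\big((\log\log\lambda)^3\big)$ for almost every $x$.
\end{itemize}
\end{theorem}

In particular, the Kolmogorov-Seliverstov-Plessner criterion $\sum|\hat f(m)|^2\log(2+|m|)<\infty$ is valid for circular sums, and so is the same criterion with any positive power of the logarithm. Theorem \ref{thm:ae} rests on the following maximal inequalities in $\R^2$.

\begin{theorem}\label{thm:max}
There is an absolute constant $C$ such that the following hold for all $f\in L^2(\R^2)$.
\begin{itemize}
\item[(i)] Let $K\ge2$ be an integer, and let $\RR\subset(0,\infty)$ satisfy $\lambda'/\lambda\ge1+2^{-K}$ for all $\lambda<\lambda'$ in $\RR$. Then
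\begin{equation}\label{est:max}
\Big\|\sup_{\lambda\in\RR}|S_\lambda(\Delta)f|\Big\|_{L^{2,\infty}(\R^2)}\le C(\log K)^3\|f\|_{L^2(\R^2)}.
\end{equation}
\item[(ii)] For $0<\delta\le1/2$,
\begin{equation}\label{est:BR}
\Big\|\sup_{\lambda>0}|S^\delta_\lambda(\Delta)f|\Big\|_{L^{2,\infty}(\R^2)}\le C\Big(\log\frac1\delta\Big)^3\|f\|_{L^2(\R^2)}.
\end{equation}
\end{itemize}
\end{theorem}

\begin{remark}
Orthogonality alone gives the constants $CK$ in \eqref{est:max} and $C/\delta$ in \eqref{est:BR}. A positive answer to Lusin's problem amounts to removing the logarithms altogether. We do not prove that.
\end{remark}

To prove \eqref{est:max} we let the radius be a measurable function $N(x)\in[1,2]$ on a set $E$. For a dyadic interval $I$ of length $2^{-k}$, put $E_I=\{x\in E:N(x)\in I\}$. A function with frequencies $|\xi|\in I$ is a sum of wave packets on $2^{k/2}\times2^k$ tubes. The argument has four main points.

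\begin{itemize}
\item Tubes in which $E_I$ has density less than $K^{-C}$ can be discarded. This is an estimate of Mizohata-Takeuchi type. The related estimates of Carbery, Iliopoulou and Wang \cite{CIW} lose a factor $2^{\epsilon k}$, which is too much here. We obtain a loss polynomial in $K$ from the bi-orthogonality of \cite{F3,Co}.

\item By C\'ordoba's maximal theorem, at a typical point of $E$ the remaining tubes belong to only $K^{O(1)}$ intervals $I$. If these intervals were the same at all points, \eqref{RM} would give a factor $\log K$. The difficulty is that they are not.

\item As in Fefferman's proof \cite{F4} of Carleson's theorem, we split the operator into layers according to the size of a counting function. We count radial intervals only and ignore the number of directions. This gives $O(\log K)$ layers. Inside a layer the directions may branch freely, but the radial intervals form a chain.

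\item The set of relevant radii is not constant along a tube. It is constant on squares slightly larger than the width of the tube, and such squares suffice to separate directions. This leads to a local version of \eqref{RM}, Lemma \ref{lem:localRM} below. The use of \eqref{RM} to gain from a small number of frequencies is in the spirit of Bourgain \cite{Bo}.
\end{itemize}

Section \ref{sec:pre} sets up the decomposition in phase space. In Section \ref{sec:main} we deduce both theorems from Propositions \ref{prop:sparse} and \ref{prop:layer}, which are proved in Sections \ref{sec:sparse} and \ref{sec:layer}. The appendix contains two local estimates that transfer the result to $\LL_\A$.

\section{The decomposition of the partial sums}\label{sec:pre}

From now on $K$ is a large integer, and implicit constants do not depend on it. Put
\[
\eta=K^{-10},\qquad D=K^{20}.
\]
We write $\Neg$ for any quantity of size $O(e^{CK-K^2})$, and call a function \emph{negligible} if its $L^2$ norm is $\Neg$. The sums over boxes and intervals below have $e^{O(K)}$ terms, so sums of negligible terms are negligible. We say that $F$ has \emph{spectrum essentially in} $X$ if $\hat F\one_{X^c}$ is negligible. For $X\subset\R^2$ we define $f_X$ by $\widehat{f_X}=\one_X\hat f$.

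\subsection{Frequency boxes}

Fix a translate of the dyadic grid on the radial axis, and another on the angular axis. An interval $I=[\lf(I),\rt(I))$ of the radial grid has \emph{level} $k$ if $|I|=2^{-k}$. Its left and right halves are $I^-$ and $I^+$. For $4\le k\le K$, a \emph{box} of level $k=k_\omega$ is a set
\[
\omega=\{\xi:\ |\xi|\in I_\omega,\ \arg\xi\in\tau_\omega\},\qquad |I_\omega|=2^{-k},\quad|\tau_\omega|=2^{-\lfloor k/2\rfloor},
\]
where $I_\omega$ and $\tau_\omega$ belong to the two grids. Any two boxes are nested or disjoint. We fix a box $\omega_0$ of level $4$ that meets $\{1\le|\xi|\le2\}$, and use only boxes contained in $\omega_0$. The letters $\omega,\rho$ always denote such boxes, and $\hat\omega$ is the parent of $\omega$.

Let $\omega^{(s)}$ be obtained from $\omega$ by removing a fraction $s\eta$ of the length from each end of $I_\omega$ and of $\tau_\omega$. We call $f$ \emph{admissible} if $\|f\|_2\le1$ and, for every $k$, $\hat f$ is supported in $\bigcup_{k_\omega=k}\omega^{(1)}$.

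Let $T_\omega$ be the rectangle centered at $0$ with half-length $2^k$ along the bisector of $\tau_\omega$ and half-width $2^{k/2}$. Let $T^*_\omega$ have the same axes and reciprocal half-sides. There is an absolute constant $C_0\ge1$ such that
\begin{equation}\label{nest}
T_\omega\subset C_0T_{\hat\omega},\qquad\text{and}\qquad T_\rho\subset C_0T_\omega,\quad T^*_\omega\subset C_0T_\rho^*\quad\text{if }\omega\subset\rho.
\end{equation}
Writing $|\cdot|_\omega$ for the norm with unit ball $T_\omega$, we set
\[
W_\omega(x)=|T_\omega|^{-1}(1+|x|_\omega)^{-10}.
\]

To make all tails negligible we use Gevrey bump functions. Fix $\varphi\ge0$ of integral one, supported in the unit disc, with $|\partial^\beta\varphi|\le C^{|\beta|+1}(\beta!)^2$. Then $\hat\varphi$ and each of its derivatives are $O(e^{-c|\xi|^{1/2}})$. Hence $\varphi$ is within $O(e^{-K^2})$ in $L^1$ of a function with spectrum in $\{|\xi|\le K^5\}$. Let $\varphi_\omega$ be the $L^1$-normalized image of $\varphi$ under a linear map taking $[-1,1]^2$ onto $DT_\omega$. Let $\varphi_k$ be the $L^1$-normalized dilate of $\varphi$ by the factor $D2^{k/2}$. We obtain the following property.

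\begin{itemize}
\item[(P1)] If $|m|\lesssim1$, then up to a uniform error $O(e^{-K^2})$ the function $m*\varphi_\omega$ has spectrum in $K^{-15}T_\omega^*$, and $m*\varphi_k$ has spectrum in $\{|\xi|\le K^{-15}2^{-k/2}\}$.
\end{itemize}
Since $K^{-15}\ll\eta$, this and \eqref{nest} give the next one.
\begin{itemize}
\item[(P2)] Suppose that $\|g\|_2\le1$ and $g$ has spectrum in $\rho^{(1)}$. The product of $g$ with boundedly many functions $m*\varphi_\omega$, where $|m|\le1$ and $\omega\subset\rho$ or $\omega=\hat\rho$, has spectrum essentially in $\rho^{(1/2)}$.
\end{itemize}
Let $Q_\omega$ be a Fourier multiplier whose symbol takes values in $[0,1]$, equals $1$ on $\omega^{(1/2)}$ and is supported in $\omega$. We take it to be a product of Gevrey cutoffs in $|\xi|$ and $\arg\xi$. After $T_\omega^*$ is rescaled to the unit square, the derivatives of the symbol are $O((C/\eta)^{|\beta|}(\beta!)^2)$. Therefore:
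\begin{itemize}
\item[(P3)] The convolution kernel of $Q_\omega$ is $O(K^CW_\omega)$, and its $L^1$ norm outside $DT_\omega$ is $O(e^{-K^2})$.
\end{itemize}
Note that $Q_\omega f=f_\omega$ when $f$ is admissible.

\subsection{The layers}

Fix a set $E\subset\R^2$ of finite measure and a measurable function $N:E\to I_{\omega_0}$ whose values are midpoints of intervals of level $K$. For any interval $J$ put $E_J=\{x\in E:N(x)\in J\}$. Let $\mu$ be a fixed negative power of $K$, chosen in \eqref{mu} below. Define
\[
Y_\omega=\{x:\ W_\omega*\one_{E_{I_\omega}}(x)>\mu\},
\]
and, for $t\ge0$,
\[
n_\rho(x,t)=\#\{I_\omega:\ \omega\subset\rho,\ x\in Y_\omega+tDT_\omega\}.
\]
We stress that $n_\rho$ counts distinct radial intervals and not boxes. It increases with $\rho$ and with $t$. By \eqref{nest},
\begin{equation}\label{shift}
n_\rho(x+y,t+C_0s)\ge n_\rho(x,t)\qquad\text{for }y\in sDT_\rho.
\end{equation}

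Let $c_0=10C_0^2$. For integers $0\le\ell\le K/2$ put
\[
t_{k,\ell}=c_0\big(K(K-k)+K-\ell\big).
\]
Thus $t_{k,\ell}\ge t_{k',\ell'}+c_0$ if $k<k'$, or if $k=k'$ and $\ell<\ell'$. For a box of level $k<K$ define
\[
w_\omega^\ell=\one_{\{n_\omega(\cdot,\,t_{k,\ell})\ge2^\ell\}}*\varphi_\omega .
\]
We set $w^\ell_\omega=0$ if $k_\omega=K$, and $w^\ell_{\hat\omega_0}=1$. Finally,
\[
e_\omega^\ell=w^\ell_{\hat\omega}-w^\ell_\omega .
\]
Informally, $e^\ell_\omega(x)=1$ means that $\omega$ is the box at which the count at $x$ drops below $2^\ell$.

\begin{lemma}\label{lem:w}
The cutoffs have the following properties.
\begin{itemize}
\item[(a)] If $\omega\subsetneq\rho$, the sets $\{w_\omega^\ell>0\}+C_0DT_\omega$ and $\{w^\ell_\rho<1\}+C_0DT_\rho$ are disjoint.
\item[(b)] If $w_\omega^{\ell+1}(x)>0$, then $w_\omega^\ell(x)=1$.
\item[(c)] If $w_\rho^{\ell+1}(x)<1$, the intervals $I_\omega$ with $\omega\subset\rho$ and $w^\ell_\omega(x)>0$ form a chain under inclusion.
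\item[(d)] If $k_\omega<K$, then $w^0_\omega=1$ on $Y_\omega$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $k=k_\omega<K$ and $x'\in x+C_0DT_\omega$. By \eqref{shift},
\begin{equation}\label{wn}
\begin{split}
w^\ell_\omega(x)>0&\ \Longrightarrow\ n_\omega(x',t_{k,\ell}+c_0/2)\ge2^\ell,\\
w^\ell_\omega(x)<1&\ \Longrightarrow\ n_\omega(x',t_{k,\ell}-c_0/2)<2^\ell.
\end{split}
\end{equation}
Together with the monotonicity of $n$ and the spacing of the $t_{k,\ell}$, this gives (a), (b) and (d).

For (c), suppose that $\omega,\omega'\subset\rho$ have disjoint radial intervals and that $w^\ell_\omega(x),w^\ell_{\omega'}(x)>0$. Both boxes have level greater than $k_\rho$. By \eqref{wn}, each of $I_\omega$ and $I_{\omega'}$ contains at least $2^\ell$ of the intervals counted by $n_\rho(x,t_{k_\rho,\ell+1}-c_0/2)$. This number is therefore at least $2^{\ell+1}$, which forces $w_\rho^{\ell+1}(x)=1$.
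\end{proof}

By (a) we have $0\le e^\ell_\omega\le1$, and
\begin{equation}\label{disj}
e^\ell_\omega e^\ell_\rho=0\qquad\text{if }\omega\subset\rho\text{ and }k_\omega\ge k_\rho+2 .
\end{equation}
Telescoping along each chain of boxes gives
\begin{equation}\label{tele}
\sum_{\omega\subset\rho}e^\ell_\omega f_\omega=w^\ell_{\hat\rho}f_\rho,\qquad\sum_{\rho\supset\omega}e^\ell_\rho=1-w^\ell_\omega .
\end{equation}

\begin{lemma}\label{lem:bessel}
For every $g\in L^2(\R^2)$,
\begin{equation}\label{bessel1}
\sum_\omega\|e^\ell_\omega Q_\omega g\|_2^2\lesssim\|g\|_2^2.
\end{equation}
If $f$ is admissible and $\Omega$ is any family of boxes, then
\begin{equation}\label{bessel2}
\Big\|\sum_{\omega\in\Omega}e^\ell_\omega f_\omega\Big\|_2^2\lesssim\sum_{\omega\in\Omega}\|e_\omega^\ell f_\omega\|_2^2+\Neg.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that all levels have the same parity. By (P2), $e^\ell_\omega f_\omega$ has spectrum essentially in $\omega$. So two terms in \eqref{bessel2} with disjoint boxes have inner product $\Neg$. Two terms with nested boxes have product zero by \eqref{disj}. This proves \eqref{bessel2}.

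The dual form of \eqref{bessel1} is $\|\sum_\omega Q_\omega(e^\ell_\omega h_\omega)\|_2^2\lesssim\sum_\omega\|h_\omega\|_2^2$. Terms with disjoint boxes are orthogonal. Let $\omega\subset\rho$ with $k_\omega\ge k_\rho+2$. By (P3) and \eqref{nest}, up to an error $O(e^{-K^2}\|h_\omega\|_2)$ in $L^2$, the function $Q_\omega(e_\omega^\ell h_\omega)$ vanishes outside $\{w^\ell_{\hat\omega}>0\}+C_0DT_{\hat\omega}$. In the same sense $Q_\rho(e_\rho^\ell h_\rho)$ vanishes outside $\{w^\ell_\rho<1\}+DT_\rho$. These sets are disjoint by Lemma \ref{lem:w}(a). The inner product is thus $O(e^{-K^2}\|h_\omega\|_2\|h_\rho\|_2)$, and \eqref{bessel1} follows.
\end{proof}

\subsection{The active radii}

Take a translate of the dyadic grid of $\R^2$. Let $\mathcal Q_k$ be the partition into its squares of side length in $[D^22^{k/2},2D^22^{k/2})$. If $j\ge k$, each square of $\mathcal Q_j$ is a union of squares of $\mathcal Q_k$. For $q\in\mathcal Q_k$ let $q^\circ$ consist of the points of $q$ at distance more than $D2^{k/2}$ from $\partial q$, and put
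\[
\zeta_k=\sum_{q\in\mathcal Q_k}\one_{q^\circ}*\varphi_k .
\]
If $m$ is constant on each square of $\mathcal Q_k$, then
\begin{equation}\label{mzeta}
m\zeta_k=\Big(m\sum_{q\in\mathcal Q_k}\one_{q^\circ}\Big)*\varphi_k .
\end{equation}

An interval $I$ of level $j$ is \emph{active at} $x$ if the square of $\mathcal Q_j$ containing $x$ meets $Y_\omega+D^2T_\omega$ for some box with $I_\omega=I$. Let $\NN(x)$ be the set of endpoints of those dyadic subintervals of $I_{\omega_0}$ that contain an interval active at $x$. We need two facts about these notions.

\begin{itemize}
\item[(N1)] If $w^\ell_\omega(x)>0$, then at least $2^\ell$ subintervals of $I_\omega$ are active at $x$. This follows from \eqref{wn}, since $t_{k,\ell}+c_0\le D$.
\item[(N2)] If $I$ has level $k$, the part of $\NN(x)$ in the interior of $I$ is constant on each square of $\mathcal Q_k$. Indeed, it is determined by the active intervals properly contained in $I$, and these have level greater than $k$.
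\end{itemize}

\begin{lemma}\label{lem:major}
Let $M=K^4D^{40}\mu^{-2}$. For a suitable translate of the grid of $\R^2$, there is $E'\subset E$ with $|E'|\ge|E|/2$ such that, at each $x\in E'$, at most $M$ intervals are active and $\zeta_k(x)=1$ for all $4\le k\le K$.
\end{lemma}

\begin{proof}
C\'ordoba's theorem \cite{Co} implies that the maximal operator over centered rectangles with fixed sides $a\ge b$ and arbitrary direction has norm $O(\log(2+a/b))$ on $L^2(\R^2)$. Summing over the dyadic dilates of $T_\omega$, we get
\[
\Big\|\sup_{\omega:\,I_\omega=I}W_\omega*\one_{E_I}\Big\|_2^2\lesssim K^2|E_I|.
\]
If $I$ is active at $x$, then $x\in Y_\omega+CD^2T_\omega$ for one of these boxes, so the supremum is $\gtrsim D^{-20}\mu$ at $x$. Hence $I$ is active on a set of measure $O(K^2D^{40}\mu^{-2}|E_I|)$. Since $\sum_I|E_I|\le K|E|$, the set where more than $M$ intervals are active has measure $O(|E|/K)$. This holds for every translate of the grid.

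For a random translate, a given point has $\zeta_k(x)\ne1$ for some $k$ with probability $O(K/D)$. So for some translate this happens only on a subset of $E$ of measure $O(K|E|/D)$.
\end{proof}

\section{The proof of the main theorems}\label{sec:main}

\subsection{The linearized estimate}

Let $f$ be admissible. For $u\in\R$ let $H_u$ be the indicator function of $\{x\in E:N(x)>u\}$. The linearized partial sum is
\[
\mathcal Sf=\sum_{k_\omega=K}H_{\rt(I_\omega)}f_\omega .
\]
We shall prove that
\begin{equation}\label{est:lin}
\|\mathcal Sf\|_{L^2(E')}\lesssim(\log K)^3 .
\end{equation}
The first ingredient deals with the tubes in which $E_I$ is sparse.

\begin{proposition}\label{prop:sparse}
There is an absolute constant $C_1$, independent of $\mu\in(0,1)$, with the following property. Fix an interval $I$. For each box with $I_\omega=I$, let $F_\omega\in L^2(\R^2)$ vanish on $Y_\omega$. Then
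\[
\Big\|\sum_{\omega:\,I_\omega=I}Q_\omega F_\omega\Big\|_{L^2(E_I)}^2\lesssim K^{C_1}\mu^{1/2}\sum_{\omega:\,I_\omega=I}\|F_\omega\|_2^2 .
\]
\end{proposition}

We now fix
\begin{equation}\label{mu}
\mu=K^{-2C_1-4},
\end{equation}
so that $\log M\lesssim\log K$. For $\omega\ne\omega_0$ let $u_\omega$ be the endpoint that $I_\omega$ shares with $I_{\hat\omega}$, and let $u_{\omega_0}=\rt(I_{\omega_0})$. Define
\[
V^\ell=\sum_\omega H_{u_\omega}e^\ell_\omega f_\omega .
\]
The second ingredient is the estimate for one layer.

\begin{proposition}\label{prop:layer}
For $0\le\ell\le K/2-1$ we have $\|V^\ell-V^{\ell+1}\|_{L^2(E')}\lesssim(\log K)^2$.
\end{proposition}

Assume both propositions for the moment. Let $\ell_*$ be the least integer with $2^{\ell_*}>M$. By (N1) and Lemma \ref{lem:major}, $w^{\ell_*}_\omega=0$ on $E'$ for every box. Hence $V^{\ell_*}=H_{u_{\omega_0}}f=0$ on $E'$. Summing Proposition \ref{prop:layer} over $\ell<\ell_*$ gives
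\begin{equation}\label{V0}
\|V^0\|_{L^2(E')}\lesssim(\log K)^3.
\end{equation}

It remains to compare $V^0$ with $\mathcal Sf$. For $k_\rho<K$ put $\rho^-=\{\xi\in\rho:|\xi|\in I_\rho^-\}$, which is a union of children of $\rho$. For every box $\omega$,
\[
H_{\rt(I_\omega)}=\sum_{\rho:\ \omega\subset\rho^-}\one_{E_{I_\rho^+}} .
\]
By \eqref{tele}, it follows that
\[
\mathcal Sf=\sum_{k_\rho<K}\one_{E_{I_\rho^+}}f_{\rho^-},\qquad
\sum_\omega H_{\rt(I_\omega)}e^0_\omega f_\omega=\sum_{k_\rho<K}\one_{E_{I^+_\rho}}w^0_\rho f_{\rho^-}.
\]
Since $H_{\lf(I)}-H_{\rt(I)}=\one_{E_I}$, we obtain
\begin{equation}\label{rem}
\mathcal Sf-V^0=\sum_{k_\omega<K}\one_{E_{I_\omega^+}}(1-w^0_\omega)f_{\omega^-}-\sum_{\omega:\ u_\omega=\lf(I_\omega)}\one_{E_{I_\omega}}e^0_\omega f_\omega .
\end{equation}

Fix a level $k<K$, and let $F_\omega$ be either $(1-w^0_\omega)f_{\omega^-}$ or $e^0_\omega f_\omega$. It vanishes on $Y_\omega$ by Lemma \ref{lem:w}(d), and $F_\omega-Q_\omega F_\omega$ is negligible by (P2). The sets $E_I$ of level $k$ are disjoint and $\sum_{k_\omega=k}\|F_\omega\|_2^2\le1$. So Proposition \ref{prop:sparse} and \eqref{mu} show that the terms of level $k$ in \eqref{rem} have a sum of $L^2$ norm $O(1/K)$. The terms of level $K$ contribute $O(1)$, by the disjointness of the $E_I$ and \eqref{bessel2}. Thus $\|\mathcal Sf-V^0\|_2\lesssim1$, and \eqref{est:lin} follows from \eqref{V0}.

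\subsection{The proof of Theorem \ref{thm:max}}

Write $S_\lambda=S_\lambda(\Delta)$.

\emph{Part (i).} Let $\phi\in C_c^\infty(\R^2)$ equal $1$ on the unit disc. The multipliers $\phi(2^{-j}\xi)$ are controlled by the Hardy-Littlewood maximal function, and $\sum_j|\one_{|\xi|<2^j}-\phi(2^{-j}\xi)|^2\lesssim1$. Hence $\|\sup_j|S_{2^j}f|\|_2\lesssim\|f\|_2$. For $2^j\le\lambda<2^{j+1}$ we have $S_\lambda f-S_{2^j}f=S_\lambda f_{\{2^j\le|\xi|<2^{j+1}\}}$, and the distribution functions of the corresponding maximal functions can be added over $j$. By scaling, we may therefore assume that $\RR\subset[1,2)$ and that $\hat f$ is supported in $\{1\le|\xi|<2\}$. We may also assume that $\arg\xi$ stays in an arc of length $1$ on this support, and, by \eqref{RM}, that $K$ is large.

We choose the radial and angular grids at random, as in \cite{F4,NTV}. Call $\xi$ bad if, for some $4\le k\le K$, it lies in $\omega\setminus\omega^{(1)}$, where $\omega$ is the box of level $k$ that contains it. This has probability at most $4K\eta$. So we can fix grids for which the part $f_{\rm bad}$ of $f$ with bad frequencies satisfies $\|f_{\rm bad}\|_2^2\le4K^{-9}\|f\|_2^2$. Since $\#\RR\le2^K$, \eqref{RM} bounds the maximal function of $f_{\rm bad}$ by $C\|f\|_2$ in $L^2$. The rest of $f$ splits among $O(1)$ boxes $\omega_0$. Thus we may assume that $f$ is admissible.

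For $\lambda\in\RR$ let $\lambda'$ be the left endpoint of the interval of level $K$ containing $\lambda$. The intervals $[\lambda',\lambda)$ are disjoint, so $\sum_{\lambda\in\RR}\|S_\lambda f-S_{\lambda'}f\|_2^2\le1$. Each $S_{\lambda'}f$ equals $0$, $f$, or $S_{\lf(I)}f$ for some $I\subset I_{\omega_0}$ of level $K$. Given $t>0$, let
\[
E=\{x:\ \max_I|S_{\lf(I)}f(x)|>t\},
\]
and let $N(x)$ be the midpoint of an interval $I$ attaining the maximum. Then $|E|<\infty$ and $|\mathcal Sf|>t$ on $E$. By Lemma \ref{lem:major} and \eqref{est:lin}, $t|E|^{1/2}\lesssim(\log K)^3$. This proves \eqref{est:max}.

\emph{Part (ii).} We have $S^\delta_\lambda(\Delta)f=\int_0^1S_{\lambda s}f\,d\nu(s)$, where $d\nu=2\delta s(1-s^2)^{\delta-1}ds$. This is a probability measure on $[0,1]$ that gives mass at most $(2\epsilon)^\delta$ to any interval of length $\epsilon$.

Let $\RR_k=\{2^j(1+m2^{-k}):j\in\Z,\ 0\le m<2^k\}$, and let $\mathcal I_k$ be the partition of $(0,\infty)$ by these points. Let $[r]_k$ be the largest element of $\RR_k$ not exceeding $r$, and put $P_I=\one_I(\sqrt\Delta)$. Pointwise,
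\[
S_rf=S_{[r]_K}f+\sum_{k\ge K}\sum_{I\in\mathcal I_k}\one_{I^+}(r)P_{I^-}f .
\]
For $I\in\mathcal I_k$ the interval $\lambda^{-1}I\cap[0,1]$ has length at most $2^{-k}$. Hence $\sum_{I\in\mathcal I_k}\nu(\lambda^{-1}I)^2\lesssim2^{-k\delta}$, and the Cauchy-Schwarz inequality gives
\[
\sup_{\lambda>0}|S^\delta_\lambda(\Delta)f|\le\sup_{r\in\RR_K}|S_rf|+C\sum_{k\ge K}2^{-k\delta/2}\Big(\sum_{I\in\mathcal I_k}|P_{I^-}f|^2\Big)^{1/2}.
\]
Take $K=\lceil\delta^{-2}\rceil$. The last sum has $L^2$ norm $O(\|f\|_2)$, and part (i) gives \eqref{est:BR}. \qed

\subsection{The proof of Theorem \ref{thm:ae}}

On the torus let $B=\T^2$. In the plane let $B$ be any disc whose closed concentric triple avoids the origin. We claim that, for $\Lambda\ge16$,
\begin{equation}\label{est:local}
\Big\|\sup_{\lambda\le\Lambda}|S_\lambda(L)f|\Big\|_{L^{2,\infty}(B)}\le C_B(\log\log\Lambda)^3\|f\|_2 .
\end{equation}

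On $\T^2$ we may assume that $f$ is a trigonometric polynomial, and use only the radii $\lambda=\sqrt{n+1/2}$ with integers $0\le n\le\Lambda^2$. Theorem \ref{thm:max}(i) applies to these radii with $K=O(\log\Lambda)$. Let $\psi$ be a Schwartz function with compact spectrum and $|\psi|\ge1$ on the unit disc. For small $\epsilon$, the Euclidean partial sums of $\psi(\epsilon x)f(x)$ at these radii equal $\psi(\epsilon x)S_\lambda(L)f(x)$. We apply \eqref{est:max}, use periodicity and let $\epsilon\to0$ to get \eqref{est:local}.

In the plane, $\Delta$ is the case $\A=0$ of \eqref{LA}. Lemma \ref{lem:trace} reduces \eqref{est:local} to integer radii. For these, Lemma \ref{lem:gauge} reduces it to Theorem \ref{thm:max}(i), again with $K=O(\log\Lambda)$. This proves the claim.

Now put $\Lambda_0=0$, $\Lambda_j=\exp\exp(2^j)$ for $j\ge1$, and $f_j=\one_{[\Lambda_j,\Lambda_{j+1})}(\sqrt L)f$. Let $f_j^*=\sup_\lambda|S_\lambda(L)f_j|$. For $\Lambda_j<\lambda\le\Lambda_{j+1}$ we have
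\[
\Big|S_\lambda(L)f-\sum_{i<j}f_i\Big|\le f^*_j,
\]
and by \eqref{est:local}
\[
|\{x\in B:f_j^*(x)>t\}|\le C_Bt^{-2}2^{6j}\|f_j\|_2^2 .
\]

Under the hypothesis of (i), $\sum_j2^{6j}\|f_j\|_2^2<\infty$. So $f_j^*\to0$ almost everywhere on $B$, by the Borel-Cantelli lemma. Also $\sum_j\|f_j\|_2<\infty$, so $\sum_jf_j$ converges to $f$ almost everywhere. This gives (i) on $B$.

For general $f\in L^2$, the same argument gives $2^{-3j}f_j^*\to0$ almost everywhere on $B$. The functions $2^{-3j}\sum_{i<j}f_i$ also tend to $0$ almost everywhere, since their $L^2$ norms are summable. This gives (ii) on $B$. In the plane, countably many discs $B$ cover $\R^2\setminus\{0\}$, and the proof is complete. \qed

\section{The proof of Proposition \ref{prop:sparse}}\label{sec:sparse}

Let $k$ be the level of $I$. All boxes in this section have $I_\omega=I$. Put $G_\omega=Q_\omega F_\omega$ and $h_\omega=W_\omega*|F_\omega|^2$. By (P3) and the form of $W_\omega$,
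\begin{equation}\label{hw}
|G_\omega|^2\lesssim K^Ch_\omega,\qquad h_\omega(x)\le(1+|x-x'|_\omega)^{10}h_\omega(x').
\end{equation}
For a dyadic arc $\sigma$ write $G_\sigma=\sum_{\tau_\omega\subset\sigma}G_\omega$. Write $\sigma\sim\sigma'$ if the two arcs have the same length $\alpha\ge2^{-\lfloor k/2\rfloor}$, are not adjacent, and have distinct adjacent parents. The Whitney decomposition gives
\begin{equation}\label{whitney}
\Big|\sum_\omega G_\omega\Big|^2\le3\sum_\omega|G_\omega|^2+\sum_{\sigma\sim\sigma'}|G_\sigma G_{\sigma'}| .
\end{equation}
Since $F_\omega$ vanishes on $Y_\omega$, the diagonal terms satisfy
\begin{equation}\label{diag}
\int_{E_I}|G_\omega|^2\lesssim K^C\int|F_\omega|^2\,(W_\omega*\one_{E_I})\le K^C\mu\|F_\omega\|_2^2 .
\end{equation}

Fix a pair $\sigma\sim\sigma'$ of length $\alpha$. Let $U_0$ be the centered rectangle of length $2^{k/2}/\alpha$ along the bisector of $\sigma$ and width $2^{k/2}$, and let $U_0^*$ be its dual. Then $U_0\subset CT_\omega$ whenever $\tau_\omega\subset\sigma\cup\sigma'$.

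We claim that the sets $\omega+\omega'+U_0^*$, with $\tau_\omega\subset\sigma$ and $\tau_{\omega'}\subset\sigma'$, have bounded overlap. Each of these boxes lies in $\xi_\omega+CU_0^*$, where $\xi_\omega$ is the point of modulus $\lf(I)$ on the bisector of $\tau_\omega$. If the sets belonging to $(\omega_1,\omega_1')$ and $(\omega_2,\omega_2')$ meet, then
\[
(\xi_{\omega_1}-\xi_{\omega_2})+(\xi_{\omega_1'}-\xi_{\omega_2'})\in CU_0^* .
\]
These two chords make an angle $O(\alpha)$ with the long side of $U_0^*$, and an angle $\gtrsim\alpha$ with each other. Stretch the short side of $U_0^*$ by $1/\alpha$. The chords become transversal, and $U_0^*$ becomes a square of side comparable to $2^{-k/2}$. So both chords have length $O(2^{-k/2})$, which proves the claim.

Tile the plane by translates $U$ of $U_0$. Let $\psi_U$ be an affine copy of a fixed Schwartz function, with $|\psi_U|\ge1$ on $U$ and spectrum in $U_0^*$. By the claim, Plancherel's theorem and \eqref{hw},
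\begin{equation}\label{bilinear}
\int_U|G_\sigma G_{\sigma'}|^2\lesssim\sum_{\tau_\omega\subset\sigma,\ \tau_{\omega'}\subset\sigma'}\int|\psi_UG_\omega G_{\omega'}|^2
\lesssim K^C|U|\Big(\sum_{\tau_\omega\subset\sigma\cup\sigma'}\inf_Uh_\omega\Big)^2 .
\end{equation}
Let $d$ be the function equal to $|E_I\cap U|/|U|$ on each $U$. By the Cauchy-Schwarz inequality on $E_I\cap U$ and \eqref{bilinear},
\[
\int_{E_I}|G_\sigma G_{\sigma'}|\lesssim K^C\sum_{\tau_\omega\subset\sigma\cup\sigma'}\int d^{1/2}h_\omega
=K^C\sum_{\tau_\omega\subset\sigma\cup\sigma'}\int|F_\omega|^2\,(W_\omega*d^{1/2}).
\]
The weight $W_\omega$ has integral $O(1)$ and varies by a bounded factor on each translate of $U_0$. Hence, outside $Y_\omega$,
\[
W_\omega*d^{1/2}\lesssim(W_\omega*d)^{1/2}\lesssim(W_\omega*\one_{E_I})^{1/2}\le\mu^{1/2}.
\]
Each $\omega$ occurs for $O(K)$ pairs $\sigma\sim\sigma'$. Combining this with \eqref{whitney} and \eqref{diag}, we obtain the proposition. \qed

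\section{The proof of Proposition \ref{prop:layer}}\label{sec:layer}

\subsection{A local Rademacher-Menshov inequality}

\begin{lemma}\label{lem:localRM}
Let $\{F_\gamma\}$ be a family of $e^{O(K)}$ functions with $\|F_\gamma\|_2\lesssim1$. Suppose that each index $\gamma$ comes with a box $\rho_\gamma$ and a nonempty open interval $J_\gamma\subset I_{\rho_\gamma}$ such that:
\begin{itemize}
\item[(1)] $F_\gamma$ has spectrum essentially in $\rho_\gamma^{(1/2)}$;
\item[(2)] if $F_\gamma(x)\neq0$, both endpoints of $J_\gamma$ belong to $\NN(x)$;
\item[(3)] if $\gamma\ne\gamma'$ and $J_\gamma\cap J_{\gamma'}\ne\emptyset$, then $\tau_{\rho_\gamma}\cap\tau_{\rho_{\gamma'}}=\emptyset$ or $F_\gamma F_{\gamma'}\equiv0$.
\end{itemize}
Then
\[
\Big\|\sum_\gamma\one_{E_{J_\gamma}}F_\gamma\Big\|^2_{L^2(E')}\lesssim(\log K)^2\sum_\gamma\|F_\gamma\|_2^2+\Neg .
\]
\end{lemma}

\begin{proof}
For each $x$ we reparametrize the radii by their rank in $\NN(x)$:
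\[
y_x(\lambda)=\#\{u\in\NN(x):u<\lambda\}+\tfrac12\one_{\NN(x)}(\lambda).
\]
Let $s_\gamma\le t_\gamma$ be the images of the endpoints of $J_\gamma$ under $y_x$. Fix a smooth function $\chi$ with $\chi=0$ on $(-\infty,1/4]$ and $\chi=1$ on $[1/2,\infty)$. For integers $h\ge0$ put
\[
\chi_{\gamma,h}(x,y)=\chi\Big(\frac{y-s_\gamma}{2^h}\Big)\chi\Big(\frac{t_\gamma-y}{2^h}\Big),\qquad\theta_{\gamma,h}=\chi_{\gamma,h}-\chi_{\gamma,h+1}.
\]
As a function of $y$, $\theta_{\gamma,h}$ is supported in $(s_\gamma,t_\gamma)$, within distance $2^h$ of the endpoints. Moreover $|\theta_{\gamma,h}|+2^h|\partial_y\theta_{\gamma,h}|\lesssim1$.

Let $x\in E'$ and $F_\gamma(x)\neq0$. Since $N(x)\notin\NN(x)$, hypothesis (2) shows that $y_x(N(x))$ is at distance at least $1/2$ from $s_\gamma$ and from $t_\gamma$. It lies between them exactly when $N(x)\in J_\gamma$. Also $\#\NN(x)\le2KM$, so $\chi_{\gamma,h}(x,\cdot)=0$ for $h>h_*:=\lceil\log_2(2KM)\rceil$. Therefore
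\[
\one_{E_{J_\gamma}}(x)=\sum_{h=0}^{h_*}\theta_{\gamma,h}\big(x,y_x(N(x))\big).
\]
Write $k_\gamma$ for the level of $\rho_\gamma$, and define, for all $x\in\R^2$,
\[
\Phi_h(x,y)=\sum_\gamma\theta_{\gamma,h}(x,y)\,\zeta_{k_\gamma}(x)F_\gamma(x).
\]
We have $\zeta_k=1$ on $E'$ and $h_*\lesssim\log K$. So it suffices to prove, for each $h$, that
\begin{equation}\label{goal}
\int_{\R^2}\sup_y|\Phi_h(x,y)|^2\,dx\lesssim\sum_\gamma\|F_\gamma\|_2^2+\Neg .
\end{equation}

The one-dimensional Sobolev inequality gives
\begin{equation}\label{sob}
\begin{split}
\sup_y|\Phi_h(x,y)|^2&\lesssim\int_\R\big(2^{-h}|\Phi_h|^2+2^h|\partial_y\Phi_h|^2\big)\,dy\\
&=\sum_{\gamma,\gamma'}m_{\gamma\gamma'}(x)\,\zeta_{k_\gamma}(x)\zeta_{k_{\gamma'}}(x)F_\gamma(x)\overline{F_{\gamma'}(x)},
\end{split}
\end{equation}
where
\[
m_{\gamma\gamma'}(x)=\int_\R\big(2^{-h}\theta_{\gamma,h}\theta_{\gamma',h}+2^h\partial_y\theta_{\gamma,h}\,\partial_y\theta_{\gamma',h}\big)\,dy .
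\]
These coefficients are $O(1)$, and they vanish if $J_\gamma\cap J_{\gamma'}=\emptyset$. The diagonal terms in \eqref{sob} give the right side of \eqref{goal}. By (3), it remains to show that a term has integral $\Neg$ when $J_\gamma\cap J_{\gamma'}\ne\emptyset$ and the two arcs are disjoint.

Consider such a term, say with $k:=k_\gamma\le k_{\gamma'}$. Then $J_\gamma$ and $J_{\gamma'}$ both lie in $I_{\rho_\gamma}$. In computing $m_{\gamma\gamma'}(x)$ we may adjoin their endpoints to $\NN(x)$, since by (2) this changes nothing where $F_\gamma F_{\gamma'}\ne0$. By translation invariance in $y$, $m_{\gamma\gamma'}(x)$ depends only on the differences between $s_\gamma,t_\gamma,s_{\gamma'},t_{\gamma'}$. These differences are now determined by the part of $\NN(x)$ in the interior of $I_{\rho_\gamma}$. By (N2), $m_{\gamma\gamma'}$ is constant on the squares of $\mathcal Q_k$.

By \eqref{mzeta} and (P1), the function $m_{\gamma\gamma'}\zeta_k\zeta_{k_{\gamma'}}$ therefore has spectrum in $\{|\xi|\le2K^{-15}2^{-k/2}\}$, up to a uniform error $O(e^{-K^2})$. On the other hand, the arcs are disjoint, so the distance from $\rho_\gamma^{(1/2)}$ to $\rho_{\gamma'}$ is $\gtrsim K^{-10}2^{-k/2}$. By (1), the integral of the term is $\Neg$. This proves \eqref{goal}.
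\end{proof}

\subsection{The decomposition of a layer}

Fix $\ell$. By \eqref{tele} and Lemma \ref{lem:w}(b), we have $\sum_{\rho\supset\omega}e_\rho^{\ell+1}=1$ wherever $e^\ell_\omega\ne0$. For the same reason, $\sum_{\omega\subset\rho}e^\ell_\omega f_\omega=f_\rho$ wherever $e^{\ell+1}_\rho\ne0$. We insert the first identity in $V^\ell$ and the second in $V^{\ell+1}$, and obtain
\begin{equation}\label{diff}
V^\ell-V^{\ell+1}=\sum_\rho\sum_{\omega\subsetneq\rho}(H_{u_\omega}-H_{u_\rho})\,e_\rho^{\ell+1}e_\omega^\ell f_\omega .
\end{equation}
Each $\omega$ in this sum has a \emph{side} $v\in\{\lf,\rt\}$, defined by $u_\omega=v(I_{\hat\omega})$. We fix $v$ and keep only the boxes $\omega$ of that side.

We next join $u_\rho$ to $u_\omega$ in $O(\log K)$ steps. Let $j=k_{\hat\omega}\ge k_\rho$. For $0\le m<k_\rho$ put $p_m=u_\rho$. For $k_\rho\le m\le j$ put $p_m=v(I_m)$, where $I_m$ is the interval of level $m$ containing $I_\omega$. Then $p_0=u_\rho$ and $p_j=u_\omega$. The binary expansion of $j$ gives
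\begin{equation}\label{binary}
H_{u_\omega}-H_{u_\rho}=\sum_{i}(H_{p_b}-H_{p_{b-2^i}}),\qquad b=2^i\lfloor j/2^i\rfloor,
\end{equation}
where the sum is over those $0\le i\le\log_2K$ for which $b$ is an odd multiple of $2^i$. The terms with $b<k_\rho$ vanish.

Fix $i$. For an interval $I$ whose level $b$ is an odd multiple of $2^i$, let
\[
\Omega_I=\{\omega\text{ of side }v:\ I_\omega\subset I,\ \ b\le k_{\hat\omega}<b+2^i\}.
\]
These families are pairwise disjoint. Suppose that $I\subset I_\rho$, $\omega\in\Omega_I$ and $\omega\subset\rho$. Then $p_b=v(I)$ and $p_{b-2^i}$ depend only on the pair $(\rho,I)$. Let $J_{\rho,I}\subset I_\rho$ be the open interval between these two points. The contribution of $v$ and $i$ to \eqref{diff} is
\begin{equation}\label{piece}
\sum_{(\rho,I):\ I\subset I_\rho}\pm\one_{E_{J_{\rho,I}}}F_{\rho,I},\qquad F_{\rho,I}=e_\rho^{\ell+1}\sum_{\omega\in\Omega_I,\ \omega\subset\rho}e^\ell_\omega f_\omega ,
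\end{equation}
where the sign depends only on $(\rho,I)$, and pairs with $J_{\rho,I}=\emptyset$ are omitted. There are $O(\log K)$ choices of $(v,i)$. So it is enough to show that \eqref{piece} has norm $O(\log K)$ in $L^2(E')$.

\subsection{The estimate of \eqref{piece}}

Put $G_I=\sum_{\omega\in\Omega_I}e^\ell_\omega f_\omega$. If $I\subset I_\rho$, each $\omega\in\Omega_I$ is either contained in $\rho$ or disjoint from it. By (P2), up to negligible errors, $Q_\rho$ reproduces $e^\ell_\omega f_\omega$ in the first case and annihilates it in the second. So $F_{\rho,I}-e_\rho^{\ell+1}Q_\rho G_I$ is negligible. We apply \eqref{bessel1}, then \eqref{bessel2}, and then \eqref{bessel1} again, and get
\begin{equation}\label{energy}
\sum_{(\rho,I)}\|F_{\rho,I}\|_2^2\lesssim\sum_I\|G_I\|_2^2+\Neg\lesssim\sum_\omega\|e^\ell_\omega f_\omega\|_2^2+\Neg\lesssim1 .
\end{equation}

Call the pair $(\rho,I)$ \emph{initial} if $b-2^i<k_\rho$, where $b$ is the level of $I$. We divide the pairs into four classes, according to whether they are initial and according to the parity of $k_\rho$. We check the hypotheses of Lemma \ref{lem:localRM} in each class.

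Hypothesis (1) follows from (P2), because $f_\omega$ has spectrum in $\rho^{(1)}$ for every $\omega\subset\rho$.

For the other two hypotheses, observe that if $F_{\rho,I}(x)\ne0$, then $w_\rho^{\ell+1}(x)<1$, and there is a box $\hat\omega$ with
\begin{equation}\label{witness}
\hat\omega\subset\rho,\qquad I_{\hat\omega}\subset I,\qquad w^\ell_{\hat\omega}(x)>0 .
\end{equation}
By (N1), $I$ then contains an interval active at $x$. Each endpoint of $J_{\rho,I}$ is an endpoint of a dyadic interval lying between $I$ and $I_\rho$. This gives (2).

For (3), take distinct pairs $(\rho,I)$ and $(\rho',I')$ in the same class. Assume that $J_{\rho,I}$ meets $J_{\rho',I'}$ and that $\tau_\rho$ meets $\tau_{\rho'}$. Then $\rho$ and $\rho'$ are nested. If $\rho\ne\rho'$, their levels differ by at least $2$, and $F_{\rho,I}F_{\rho',I'}\equiv0$ by \eqref{disj}.

Suppose now that $\rho=\rho'$, and that $F_{\rho,I}(x)F_{\rho,I'}(x)\ne0$ for some $x$. By \eqref{witness} and Lemma \ref{lem:w}(c), the intervals $I$ and $I'$ intersect; say $I'\subsetneq I$. Their levels $b<b'$ are odd multiples of $2^i$, so $b'-2^i>b\ge k_\rho$. Thus $(\rho,I')$ is not initial, and hence neither is $(\rho,I)$. Let $I_m$ be the interval of level $m$ containing $I'$. Then $J_{\rho,I}$ lies between $v(I_{b-2^i})$ and $v(I_b)$, while $J_{\rho,I'}$ lies between $v(I_{b'-2^i})$ and $v(I_{b'})$. Since $v(I_m)$ is monotone in $m$, these open intervals are disjoint. This contradiction proves (3).

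Lemma \ref{lem:localRM} and \eqref{energy} now show that \eqref{piece} has norm $O(\log K)$ in $L^2(E')$. This completes the proof of Proposition \ref{prop:layer}. \qed

\section{Appendix: Two local estimates for $\LL_\A$}

The two lemmas below are variants of the localization principle of Carbery and Soria \cite{CSo}. Throughout, $B$ is a disc whose closed concentric triple $3B$ avoids the origin, and $P_I=\one_I(\sqrt{\LL_\A})$.

\begin{lemma}\label{lem:trace}
For $f\in L^2(\R^2)$,
\[
\Big\|\sup_{\lambda>0}\big|S_\lambda(\LL_\A)f-S_{\lfloor\lambda\rfloor}(\LL_\A)f\big|\Big\|_{L^2(B)}\le C_B\|f\|_2 .
\]
\end{lemma}

\begin{proof}
We separate variables as in \cite[Section 2]{MYZ}. The angular part of $\LL_\A$ has an orthonormal basis of eigenfunctions $\phi_m$, $m\in\Z$, of constant modulus. The eigenvalues are $\nu_m^2$, where $\nu_m=|m+\alpha|$ and $\alpha$ is the flux. Thus
\[
P_If(r,\theta)=\sum_m\phi_m(\theta)\int_IJ_{\nu_m}(rs)b_m(s)\,s\,ds,\qquad\|P_If\|_2^2=\sum_m\int_I|b_m(s)|^2s\,ds .
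\]
Since $\sum_mJ_{\nu_m}(t)^2$ is locally bounded, $S_\lambda(\LL_\A)f(x)$ is continuous in $\lambda$ for each $x\ne0$.

For $\nu\ge0$ and $t>0$ one has the uniform bound $J_\nu(t)^2\le\frac2\pi|t^2-(\nu^2-\frac14)_+|^{-1/2}$; see \cite{Kr}. Hence $\int_0^RJ_\nu(rs)^2r\,dr\lesssim R/s$. By the Cauchy-Schwarz inequality in $s$,
\begin{equation}\label{trace}
\|P_If\|_{L^2(|x|<R)}^2\lesssim R\,|I|\,\|P_If\|_2^2 .
\end{equation}
By the binary expansion of $\lambda$, the supremum in the lemma is at most
\[
\sum_{k\ge1}\Big(\sum_{|I|=2^{-k}}|P_If|^2\Big)^{1/2},
\]
where $I$ runs over the standard dyadic intervals. By \eqref{trace}, the $k$th term has norm at most $C_B2^{-k/2}\|f\|_2$ in $L^2(B)$.
\end{proof}

\begin{lemma}\label{lem:gauge}
There is a real function $\Theta$ on $3B$ such that, for all $f\in L^2(\R^2)$ and $g=e^{i\Theta}\one_{2B}f$,
\[
\sum_{n\ge1}\big\|S_n(\LL_\A)f-e^{-i\Theta}S_n(\Delta)g\big\|_{L^2(B)}^2\le C_B\|f\|_2^2 .
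\]
\end{lemma}

\begin{proof}
By transversality, the potential $\A(\hat x)/|x|$ is a closed one-form $A(\theta)\,d\theta$. So it equals $\nabla\Theta$ on $3B$, and there $\LL_\A=e^{-i\Theta}\Delta e^{i\Theta}$. Let $r$ be the radius of $B$. Finite propagation speed for the wave equation gives
\[
\cos(t\sqrt{\LL_\A})f=e^{-i\Theta}\cos(t\sqrt\Delta)g\qquad\text{on }B,\quad|t|<r .
\]
Let $\psi$ be an even Schwartz function on $\R$ of integral one, with spectrum in $(-r,r)$, and put $m_n=\one_{(-n,n)}*\psi$. By Fourier inversion, $m_n(\sqrt{\LL_\A})f=e^{-i\Theta}m_n(\sqrt\Delta)g$ on $B$. For $s\ge0$ we have $|m_n(s)-\one_{[0,n)}(s)|\le C_B(1+|s-n|)^{-1}$. Hence $\sum_n|m_n-\one_{[0,n)}|^2\le C_B$ on $[0,\infty)$. The lemma follows from the spectral theorem, applied to each of the two operators.
\end{proof}

\end{document}
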